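\documentclass[11pt]{amsart}

\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\title[The bounded negativity problem]{The bounded negativity problem for symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the self-intersection numbers of connected symplectic surfaces in a fixed closed symplectic 4-manifold need not be bounded from below. For a symplectic form on the $N$-fold blow-up of the projective plane, a bound exists if and only if $N\leq 9$. The proofs combine circle sums with the action of diffeomorphism groups, both on a normal disc and on the second homology.
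\end{abstract}

\maketitle

\section{Introduction}

The bounded negativity conjecture, usually traced back to Enriques, predicts that on a smooth complex projective surface the self-intersection numbers of irreducible curves have a lower bound; see \cite{BH}. It holds if the anticanonical class is effective, so the basic test case is the plane blown up in ten or more points. In positive characteristic it is false, even for rational surfaces \cite{ChD}. There is a natural symplectic version. We say that a closed symplectic 4-manifold $(X,\omega)$ has {\em bounded negativity} if the self-intersection numbers of its connected embedded symplectic surfaces are bounded from below. Does every closed symplectic 4-manifold have this property? Since an irreducible complex curve can be perturbed to a symplectic surface \cite{LU}, a positive answer would imply the classical conjecture.

The symplectic question was taken up by Dorfmeister in the preprint \cite{Dor}, which announced a positive answer in Kodaira dimension $-\infty$. Negative curves on the plane blown up in at most nine points are well understood for all tamed almost complex structures \cite{Z}, and for smooth surfaces of fixed genus there are bounds in divisible and characteristic classes \cite{H2}. In the other direction, very negative surfaces have been constructed in Lefschetz fibrations, elliptic surfaces and symplectic sums \cite{Ak, BKM, SS}. In these constructions, as for the negative sections of Hirzebruch surfaces, the manifold or the symplectic form has to change as the self-intersection decreases. To our knowledge, no closed symplectic 4-manifold without bounded negativity was known.

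We show that the answer is negative. For blow-ups of the plane we get a complete solution, which in particular contradicts the statement announced in \cite{Dor}:
\begin{thm}\label{thm rational}
Let $\omega$ be an arbitrary symplectic form on $\CP^2\#N\CPb$. Then $\omega$ has bounded negativity if and only if $N\leq 9$.
\end{thm}
The failure is not special to rational surfaces, and it also occurs for minimal manifolds:
\begin{thm}\label{thm other}
\begin{enumerate}
\item Every closed symplectic 4-manifold has a symplectic blow-up, in finitely many points, without bounded negativity.
\item The elliptic surface $E(n)$ has a symplectic form without bounded negativity if and only if $n\geq 3$.
\item A smooth surface of degree $d$ in $\CP^3$ with the Fubini-Study form has bounded negativity if and only if $d\leq 4$.
\end{enumerate}
\end{thm}

Our strategy has parallels with Hamilton's work \cite{H1} on the minimal genus problem for elliptic surfaces. There a transitive group of diffeomorphisms moves a homology class into a standard position, where a surface is built from parallel copies with the circle sum of Li and Li \cite{LiLi}. We first work in the normal direction of a surface. The circle sum of parallel copies can be twisted by any diffeomorphism of the normal disc that permutes the copies, and each twist uses up one handle. By transitivity, a single diffeomorphism moves arbitrarily many branch points into standard position. Together with the displacement trick of Burago, Ivanov and Polterovich \cite{BIP}, this shows that a fixed number of handles suffices to make the self-intersection as negative as we like. We then use the action on second homology, as in \cite{H1}, to pass from certain K\"ahler forms on rational surfaces to all symplectic forms.

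The surfaces we construct are not complex curves and their genus tends to infinity. We therefore make no claim about the classical conjecture or about negative spheres in the $K3$ surface.

\subsection*{Notations} All 4-manifolds are closed, connected and oriented, and symplectic forms induce the given orientation. Surfaces in them are closed and embedded unless stated otherwise. We use one symbol for a surface, its homology class and the Poincar\'e dual class. The canonical class is denoted by $K$, so that a connected symplectic surface satisfies $2g(\Sigma)-2=\Sigma^2+K\cdot\Sigma$. Commutators are $[x,y]=xyx^{-1}y^{-1}$.

\section{Action of the braid group}\label{section braid}

The braid group $B_n$ is the mapping class group of a disc with $n$ marked points, which we place on a horizontal line. Its standard generators are $\sigma_1,\ldots,\sigma_{n-1}$, and $B_k\subset B_n$ is the subgroup belonging to the first $k$ points. A {\em half twist} is a conjugate of $\sigma_1$, that is, the positive half twist along an arc joining two marked points. A braid is {\em quasipositive} if it is a possibly empty product of half twists. We set
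\begin{equation*}
\delta_n=\sigma_1\cdots\sigma_{n-1},\qquad \bar\delta_n=\sigma_{n-1}\cdots\sigma_1,\qquad \Delta_n^2=\delta_n^n.
\end{equation*}
The braids $\delta_n$ and $\bar\delta_n$ are conjugate, the full twist $\Delta_n^2$ is central, and
\begin{equation}\label{eqn shift}
\delta_n\sigma_i\delta_n^{-1}=\sigma_{i+1}\quad\text{for $i\leq n-2$}.
\end{equation}
The braid in which the last point circles once around all the others is
\begin{equation*}
\rho_n=\bar\delta_n\delta_n=\Delta_n^2\Delta_{n-1}^{-2}.
\end{equation*}
We need the following transitivity properties, which are instances of the change of coordinates principle \cite[Section 1.3]{FM}. Up to isotopy, $B_n$ acts transitively on subdiscs containing a given number of marked points. It also acts transitively on systems of a given number of pairwise disjoint arcs joining marked points.

\begin{defn}
For $x,y\in B_n$ we write $x\succ_r y$ if $x=yQc$, where $Q$ is quasipositive and $c$ is a product of $r$ commutators.
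\end{defn}
Both conditions on $Q$ and $c$ are invariant under conjugation. This gives the following rules:
\begin{itemize}
\item If $x\succ_r y$ and $y\succ_{r'}z$, then $x\succ_{r+r'}z$.
\item If $x\succ_r y$, then $uxv\succ_r uyv$ for all $u,v$.
\item If $y$ is obtained from a positive word $x$ by deleting letters, then $x\succ_0 y$.
\item If $x$ and $y$ are conjugate, then $x\succ_1 y$.
\end{itemize}

Suppose that $mk\leq n$. For $1\leq i\leq m$ let $\iota_i\colon B_k\rightarrow B_n$ be the inclusion as the $i$-th block of $k$ consecutive points. Different blocks commute. The next lemma is the displacement trick from \cite{BIP}.
\begin{lem}[Burago-Ivanov-Polterovich]\label{lem BIP}
Let $x_1,\ldots,x_m\in B_k$ and $mk\leq n$. Then the braids $x_1\cdots x_m$ and $\iota_1(x_1)\cdots\iota_m(x_m)$ differ by one commutator in $B_n$.
\end{lem}
\begin{proof}
By equation \eqref{eqn shift}, conjugation by $\theta=\delta_n^k$ takes $\iota_i$ to $\iota_{i+1}$ for $i<m$. Let $y_i=x_{i+1}\cdots x_m$ and $y=\iota_1(y_1)\cdots\iota_{m-1}(y_{m-1})$. Then
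\begin{equation*}
[\theta,y]=\iota_1(y_1^{-1})\,\iota_2(x_2)\cdots\iota_m(x_m).
\end{equation*}
Multiplying on the left by $\iota_1(x_1y_1)=x_1\cdots x_m$ gives the claim.
\end{proof}

\begin{lem}\label{lem small}
Suppose that each of $U,V\in B_n$ is a product of $\ell$ half twists along arcs in a subdisc containing at most $p$ marked points. The two subdiscs may be different. If $p\ell\leq n$, then $V\succ_3 U$.
\end{lem}
\begin{proof}
By transitivity on subdiscs, a conjugate of $U$ is a product of $\ell$ half twists in $B_p$. Lemma \ref{lem BIP} shows that $U$ differs by one commutator from a product of $\ell$ half twists along pairwise disjoint arcs. The same holds for $V$. By transitivity on systems of arcs, these two products are conjugate.
\end{proof}

We will cut powers of $\delta_n$ into blocks and keep track of what is lost at the cuts.
\begin{lem}\label{lem cut}
Let $a\geq 1$ and $1\leq p_1<\cdots<p_t\leq n-a$. Let $w$ be the word $\delta_n$ with the letters $\sigma_{p_1},\ldots,\sigma_{p_t}$ deleted. Then $\delta_n^a=Uw^a$, where $U$ is a product of $at$ half twists along arcs in a subdisc containing at most $a(t+1)$ marked points.
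\end{lem}
\begin{proof}
For $p<q$ consider
\begin{equation*}
\tau_{p,q}=(\sigma_p\cdots\sigma_{q-2})\,\sigma_{q-1}\,(\sigma_p\cdots\sigma_{q-2})^{-1}.
\end{equation*}
This is the half twist along an arc from the $p$-th to the $q$-th point. All these arcs run on the same side of the line of marked points. Hence any collection of them lies in a subdisc containing no marked points other than their endpoints. Set $p_0=0$. Moving the deleted letters to the left, we get
\begin{equation*}
\delta_n=uw,\qquad u=\tau_{p_0+1,p_1+1}\cdots\tau_{p_{t-1}+1,p_t+1}.
\end{equation*}
Expanding $w^a=(u^{-1}\delta_n)^a$ shows that $\delta_n^a=Uw^a$ with
\begin{equation*}
U=(\delta_n^{a-1}u\delta_n^{1-a})\cdots(\delta_nu\delta_n^{-1})\,u.
\end{equation*}
By equation \eqref{eqn shift} we have $\delta_n\tau_{p,q}\delta_n^{-1}=\tau_{p+1,q+1}$ for $q<n$. So $U$ is a product of $at$ half twists $\tau_{p,q}$ with endpoints among the points $p_i+c$, where $0\leq i\leq t$ and $1\leq c\leq a$.
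\end{proof}

We can now prove the main algebraic statement. It is essential that the number of commutators does not depend on $j$, $s$ or $t$.
\begin{prop}\label{prop main}
Let $j,s,t$ be positive integers. Let $k$ be a sufficiently large multiple of $2j$ and set
\begin{equation*}
n=\frac{sk^2}{2j}-t.
\end{equation*}
Then there is a product $R$ of $j$ conjugates of $\rho_n$ such that $R\succ_6\Delta_k^{2s}$ in $B_n$.
\end{prop}
\begin{proof}
Set $a=2j$ and $m=sk/a$, so that $n=mk-t$. We take $k$ so large that
\begin{equation*}
t+a\leq k\leq n,\qquad t\leq m-1,\qquad tk+a\leq n,\qquad a^2t(t+1)\leq n.
\end{equation*}
Let $R$ be the product of the conjugates $\bar\delta_n^i\rho_n\bar\delta_n^{-i}$ for $i=j-1,\ldots,0$, in this order. The product telescopes to $R=\bar\delta_n^j\delta_n^j$. Since $\bar\delta_n^j$ is conjugate to $\delta_n^j$, we have $R\succ_1\delta_n^a$.

We apply Lemma \ref{lem cut} twice. Deleting $\sigma_k,\sigma_{2k},\ldots,\sigma_{tk}$ from $\delta_n$ gives a word $w$, and deleting $\sigma_1,\ldots,\sigma_t$ from $\delta_k$ gives a word $w_0$, with
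\begin{equation*}
\delta_n^a=Vw^a,\qquad \delta_k^a=Uw_0^a.
\end{equation*}
By Lemma \ref{lem small}, with $\ell=at$ and $p=a(t+1)$, we have $V\succ_3U$.

Now delete from $w^a$ all remaining letters whose index is a multiple of $k$. This divides the $n$ points into $m-1$ blocks of size $k$ and a last block of size $k-t$. Hence
\begin{equation*}
w^a\succ_0 x\cdot\iota_1(\delta_k^a)\cdots\iota_{m-1}(\delta_k^a),\qquad x=(\sigma_{(m-1)k+1}\cdots\sigma_{n-1})^a.
\end{equation*}
The braid $x$ is conjugate to $w_0^a=(\sigma_{t+1}\cdots\sigma_{k-1})^a$ by equation \eqref{eqn shift}. As $(m-1)k\leq n$, Lemma \ref{lem BIP} applies to the other blocks. Thus $w^a\succ_2w_0^a\delta_k^{a(m-1)}$. Altogether,
\begin{equation*}
R\succ_1Vw^a\succ_2Vw_0^a\delta_k^{a(m-1)}\succ_3Uw_0^a\delta_k^{a(m-1)}=\delta_k^{am}.
\end{equation*}
Since $am=sk$, the last braid is $\Delta_k^{2s}$.
\end{proof}

\section{Negative surfaces near a reducible curve}

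The surfaces will be constructed in a neighbourhood of the following configuration. It is modelled on a fibre with two components in a fibration of genus at least two, together with a curve that meets only one of them.
\begin{defn}
An {\em admissible triple} $(C,C',S)$ in $(X,\omega)$ consists of three connected symplectic surfaces, intersecting transversely and positively, such that:
\begin{enumerate}
\item $C^2=C'^2=-s$ and $C\cdot C'=s$ for some $s\geq 1$;
\item $S$ is disjoint from $C'$ and $j=S\cdot C\geq 1$;
\item $g(C)\geq 1$ and $K\cdot(C+C')>0$.
\end{enumerate}
\end{defn}
By the adjunction formula, the last inequality is equivalent to $g(C)+g(C')+s\geq 3$. Note that the class $C+C'$ is orthogonal to both $C$ and $C'$.

The next lemma turns relations in the braid group into symplectic surfaces. The description of braided surfaces by quasipositive braids used in its proof goes back to Rudolph \cite{Ru}.
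\begin{lem}\label{lem realize}
Let $(C,C',S)$ be an admissible triple, $1\leq k\leq n$ and $r<g(C)$. Suppose that $R\succ_r\Delta_k^{2s}$ in $B_n$, where $R$ is a product of $j$ conjugates of $\rho_n$. Then the class
\begin{equation*}
S+nC+(n-k)C'
\end{equation*}
is represented by a connected $\omega$-symplectic surface.
\end{lem}
\begin{proof}
After a small isotopy we can assume that all intersections are $\omega$-orthogonal \cite[Lemma 2.3]{Go}. Around the $s+j$ intersection points we choose disjoint charts with complex coordinates $|x|,|y|<2$, in which $C=\{y=0\}$ and the other surface is $\{x=0\}$. We can arrange that $\omega$ is a multiple of the standard form at the origin. After shrinking and rescaling the charts, their complex structures are then tamed by $\omega$. We identify tubular neighbourhoods of the three surfaces with neighbourhoods of the zero sections in complex line bundles, in such a way that in the charts the projections and the fibre coordinates are given by $x$ and $y$.

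We first define the surface in the bidiscs $|x|,|y|\leq 1$. Fix distinct complex numbers $c_1,\ldots,c_{n-k}$ of modulus $1$ and distinct complex numbers $a_1,\ldots,a_n$ of modulus $\frac{1}{4}$. Let $\epsilon>0$ be small. At each point of $C\cap C'$ we take the curves
\begin{equation}\label{eqn node 1}
xy=\epsilon c_i\quad(1\leq i\leq n-k),\qquad y=\epsilon a_i\quad(1\leq i\leq k).
\end{equation}
At each point of $C\cap S$ we take the curves
\begin{equation}\label{eqn node 2}
xy=\epsilon,\qquad y=\epsilon a_i\quad(1\leq i\leq n-1).
\end{equation}
In each bidisc these curves are smooth and pairwise disjoint.

The normal bundle of $C'$ has degree $-s$. Hence, on the complement of the $s$ intersection points, it has a nowhere vanishing section $\phi'$ which equals $1/y$ near the discs $|y|\leq 1$. We continue the curves $xy=\epsilon c_i$ over the rest of $C'$ as the disjoint graphs of $\epsilon c_i\phi'$. Similarly, we continue the curves $xy=\epsilon$ over the rest of $S$ as the graph of $\epsilon\phi$, where $\phi$ is any smooth section which equals $1/y$ near the discs $|y|\leq 1$. Zeros of $\phi$ do no harm, because there is only one sheet over $S$.

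It remains to extend the surface over the complement $P$ of the $s+j$ discs $|x|<1$ in $C$. Let $\nu$ be the normal bundle of $C$. We look for an embedded compact surface $Z\subset\nu|_P$ such that:
\begin{itemize}
\item the projection $Z\rightarrow P$ is an $n$-fold branched covering;
\item near $\partial P$ the surface $Z$ is given by \eqref{eqn node 1} and \eqref{eqn node 2} with $\epsilon=1$;
\item all branch values $x_0$ lie in the annulus $\frac{3}{2}<|x|<2$ of one chart, and near them $Z$ consists of the curve $y^2=x-x_0$ and constant sheets.
\end{itemize}
As $x$ runs counterclockwise around $|x|=1$, the outer $n-k$ points in \eqref{eqn node 1} turn once clockwise around the inner $k$ points, which stay fixed. The resulting braid is conjugate to $\Delta_n^{-2}\Delta_k^2$. In the same way \eqref{eqn node 2} gives a conjugate of $\rho_n^{-1}$, and a small circle around a branch value gives a half twist.

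Remove small discs around the branch values and trivialize $\nu$ over $P$. What remains of $Z$ is then a map from a surface with boundary to the configuration space of $n$ points in $\mathbb{C}$. Every homomorphism from the fundamental group of this surface to $B_n$ is induced by such a map, and the boundary loops can be prescribed within their conjugacy classes. Passing from the trivializations in the charts to the one over $P$ contributes in total $\deg\nu=-s$ central full twists. Therefore $Z$ exists as soon as we have a relation
\begin{equation}\label{eqn relation}
R^{-1}\cdot(\Delta_n^{-2}\Delta_k^2)^s\cdot Q\cdot\prod_{i=1}^{g(C)}[\alpha_i,\beta_i]=\Delta_n^{-2s}
\end{equation}
with $Q$ quasipositive. Here $\alpha_i$ and $\beta_i$ are the monodromies along the $i$-th handle, and each half twist in $Q$ gives one branch point. (The signs can be checked on exponent sums: the discriminant is a section of $\nu^{n(n-1)}$ and has a positive zero at each branch value.)

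The assumption $R\succ_r\Delta_k^{2s}$ is exactly relation \eqref{eqn relation} with $r$ commutators. Since $r<g(C)$, at least one handle is left. We give it the monodromies $\delta_n$ and $1$, and any further handles get trivial monodromy. As $\delta_n$ permutes the sheets cyclically, $Z$ is connected.

Let $\Sigma_\epsilon$ be the union of the pieces constructed before and the surface $\epsilon Z$, obtained by scaling the fibres of $\nu$. For small $\epsilon$ this is a smooth embedded closed surface. It is connected, since every piece is attached to $\epsilon Z$. In the bidiscs and over fixed discs around the branch values it is holomorphic for a complex structure tamed by $\omega$, hence symplectic. Elsewhere it is locally a union of graphs over compact parts of $C$, $C'$ and $S$, which converge to the zero section in the $C^1$-topology as $\epsilon\rightarrow 0$. So $\Sigma_\epsilon$ is symplectic for small $\epsilon$. It lies in a regular neighbourhood of $C\cup C'\cup S$ and covers these surfaces with degrees $n$, $n-k$ and $1$. This determines its homology class.
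\end{proof}

To combine this with Proposition \ref{prop main} we need $g(C)\geq 7$. This can be achieved with circle sums.
\begin{lem}\label{lem circle sum}
If $(X,\omega)$ contains an admissible triple, then it contains admissible triples with $g(C)$ arbitrarily large.
\end{lem}
\begin{proof}
We carry out the construction in Lemma \ref{lem realize} with $k=1$ and without the surface $S$. Thus we remove only the $s$ discs around $C\cap C'$, and $R=1$. Since $\Delta_1^2=1$, relation \eqref{eqn relation} holds with $Q=1$ and trivial commutators. As $g(C)\geq 1$, we can again give one handle the monodromies $\delta_n$ and $1$. The result is a connected symplectic surface $\hat C$ in the class $C+(n-1)(C+C')$. It is the circle sum of $C$ and $n-1$ parallel smoothings of $C\cup C'$.

The surface $\hat C$ meets $C'$ only in the point $(0,\epsilon a_1)$ of each of the $s$ charts. Near $S$ it consists of $n$ sheets which are $C^1$-close to $C$. Hence all intersections are transverse and positive. We have $\hat C^2=-s$, $\hat C\cdot C'=s$ and $\hat C+C'=n(C+C')$, so $(\hat C,C',S)$ is admissible. The adjunction formula gives
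\begin{equation*}
2g(\hat C)-2=2g(C)-2+(n-1)K\cdot(C+C'),
\end{equation*}
which tends to infinity with $n$.
\end{proof}

\begin{thm}\label{thm triple}
A closed symplectic 4-manifold that contains an admissible triple does not have bounded negativity.
\end{thm}
\begin{proof}
By Lemma \ref{lem circle sum} we can assume that $g(C)\geq 7$. We fix this triple and hence the numbers $j$ and $s$. Given $t\geq 1$, choose $k$ and $n$ as in Proposition \ref{prop main}. Lemma \ref{lem realize} gives a connected symplectic surface in the class $\Sigma=S+n(C+C')-kC'$. Its self-intersection is
\begin{equation*}
\Sigma^2=S^2+2jn-sk^2=S^2-2jt.
\end{equation*}
Since $t$ is arbitrary, the claim follows.
\end{proof}

We can now prove the first part of Theorem \ref{thm other}.
\begin{cor}
Every closed symplectic 4-manifold has a symplectic blow-up without bounded negativity.
\end{cor}
\begin{proof}
Apply Donaldson's construction \cite{Don} to a rational symplectic form close to the given one. This yields a connected surface $\Sigma$, symplectic for the given form, of genus at least two and self-intersection $e>0$. Let $S$ be a small push-off that meets $\Sigma$ transversely in $e$ positive points. Perform small symplectic blow-ups at $e+1$ points of $\Sigma\setminus S$. Let $C$ be the proper transform of $\Sigma$ and $C'$ one of the exceptional spheres. Then $(C,C',S)$ is admissible with $s=1$ and $j=e$.
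\end{proof}

\begin{rem}
Let $X$ be the product of $\CP^1$ and a curve of genus at least two, blown up in one point. The proper transform of the horizontal curve through this point, the exceptional sphere and a general rational fibre form an admissible triple. Hence no K\"ahler form on $X$ has bounded negativity, although $X$ contains only three irreducible complex curves of negative self-intersection.
\end{rem}

\section{Bounded negativity problem for rational surfaces}

Let $X_N=\CP^2\#N\CPb$, with standard basis $H,E_1,\ldots,E_N$ and standard canonical class $K=-3H+E_1+\cdots+E_N$. We use the following facts due to Lalonde-McDuff, McDuff and Li-Liu; see \cite{LL} and \cite[Section 3]{Li}.
\begin{thm}\label{thm unique}
Every symplectic form on $X_N$ is diffeomorphic to one with canonical class $K$, and every such form is positive on the class $H$. Cohomologous symplectic forms on $X_N$ are diffeomorphic.
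\end{thm}
Suppose that $\omega$ has canonical class $K$. Since $b_2^+=1$, the light cone lemma shows that $\omega(A)>0$ for every class $A$ with $A^2\geq 0$ and $A\cdot H>0$.

The case of at most nine blow-ups is standard; compare \cite{Z}. We include the argument for completeness.
\begin{prop}\label{prop nine}
For $N\leq 9$ every symplectic form on $X_N$ has bounded negativity.
\end{prop}
\begin{proof}
We can assume that $\omega$ has canonical class $K$. Since $K^2\geq 0$, we have $\omega(K)<0$. Let $\Sigma$ be a connected symplectic surface and $J$ a compatible almost complex structure for which $\Sigma$ is holomorphic. By the wall crossing formula and Taubes' theorem \cite{T, LL}, if $A^2-K\cdot A\geq 0$, then $A$ or $K-A$ is represented by a $J$-holomorphic curve, possibly reducible and with multiplicities. We apply this to $A=-K$. As $2K$ has negative area, $-K$ is represented by such a curve.

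If $\Sigma$ is not a component of this curve, then $K\cdot\Sigma\leq 0$ by positivity of intersections, and $\Sigma^2\geq -2$ by the adjunction formula. If $\Sigma$ is a component, then $0<\omega(\Sigma)\leq\omega(-K)$, while the adjunction formula gives $(2\Sigma+K)^2\geq K^2-8$. The intersection form is negative definite on the orthogonal complement of $[\omega]$, so only finitely many classes satisfy these two conditions.
\end{proof}

For $N\geq 10$ we write $\kappa=3H-E_1-\cdots-E_{10}$. We find an admissible triple with the help of two Halphen pencils.
\begin{lem}\label{lem Halphen}
For $N\geq 10$ there is a blow-up of $\CP^2$ in $N$ points that contains smooth elliptic curves in the classes
\begin{equation*}
C=2\kappa+E_{10},\qquad C'=3\kappa+2E_9,\qquad S=3\kappa+3E_9,
\end{equation*}
which form an admissible triple for every K\"ahler form.
\end{lem}
\begin{proof}
Let $Y$ be the blow-up of $\CP^2$ in eight general points. The anticanonical pencil of $Y$ has one base point, which we take as the origin of each smooth member. Let $T_m$ be the curve of points of exact order $m$ on smooth members. It is a finite unramified covering of the set of smooth members. Suppose that we blow up a point of $T_m$. The proper transform $\Gamma$ of the member through this point has a normal bundle of order $m$. Hence $|m\Gamma|$ is a pencil without base points whose general member is a smooth connected elliptic curve; see \cite[Section 2]{CaD}.

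We choose $p_9\in T_2$ and $p_{10}\in T_3$ such that each of the two points lies on a smooth member of the pencil defined by the other one. To see that this is possible, fix $p_9$. Every irreducible component of $T_3$ meets the corresponding curve $\Gamma$ and is not contained in it. It is therefore not contained in any member of $|2\Gamma|$. So all but finitely many $p_{10}\in T_3$ lie on a smooth member. The same argument works with the roles exchanged. Thus both conditions define Zariski open and dense subsets of $T_2\times T_3$.

Blow up $p_9$ and $p_{10}$. The two pencils have classes $2(\kappa+E_{10})$ and $3(\kappa+E_9)$. Let $C$ be the proper transform of the member of the first pencil through $p_{10}$, let $C'$ be the proper transform of the member of the second pencil through $p_9$, and let $S$ be a general member of the second pencil. These curves have the stated classes. From $\kappa^2=-1$ and $\kappa\cdot E_9=\kappa\cdot E_{10}=1$ we get
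\begin{equation*}
C^2=C'^2=-1,\qquad C\cdot C'=1,\qquad S\cdot C=3,\qquad K\cdot(C+C')=2.
\end{equation*}
The curves $C$ and $C'$ meet transversely, because their intersection number is one. The curve $S$ is disjoint from $C'$ and, being general, transverse to $C$. For $N>10$ we blow up further points away from the three curves.
\end{proof}

By Theorem \ref{thm triple}, no K\"ahler form on this surface has bounded negativity. To reach all symplectic forms we need two more results. The first is due to Wall \cite{W}, and the second is the description of the relative symplectic cone by McDuff and Opshtein \cite[Section 1.2]{MO}.
\begin{thm}[Wall]\label{thm Wall}
Every automorphism of the intersection form of $X_9$ is induced by an orientation preserving diffeomorphism.
\end{thm}
\begin{thm}[McDuff-Opshtein]\label{thm MO}
Let $\omega_0$ and $\omega$ be symplectic forms on $X_N$ with canonical class $K$. Let $D$ be a finite union of $\omega_0$-symplectic surfaces with only transverse $\omega_0$-orthogonal double points. If $[\omega]$ is positive on every component of $D$, then $[\omega]$ contains a symplectic form for which all components of $D$ are symplectic.
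\end{thm}
A given form need not be positive on the classes in Lemma \ref{lem Halphen}. We correct this with a diffeomorphism that acts by a transvection, like the one used in \cite[Section 4]{H1}.
\begin{prop}\label{prop ten}
For $N\geq 10$ no symplectic form on $X_N$ has bounded negativity.
\end{prop}
\begin{proof}
We can assume that $\omega$ has canonical class $K$. Let $f=\kappa+E_1$ and $v=E_2-E_3$. Then $f^2=f\cdot v=0$ and $v^2=-2$, and both classes are orthogonal to $\kappa$ and $K$. For an integer $l$ consider the isometry
\begin{equation*}
\phi_l(A)=A+l(A\cdot f)v-l(A\cdot v)f+l^2(A\cdot f)f.
\end{equation*}
It fixes $\kappa$ and $K$, and it is the identity on the orthogonal complement of the span of $H,E_2,\ldots,E_{10}$. This span is the homology of a connected summand $X_9$. By Theorem \ref{thm Wall}, $\phi_l$ is induced by a diffeomorphism of this summand. After an isotopy it is the identity on a ball and extends to $X_N$.

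Let $\omega_l$ be the pullback of $\omega$ under this diffeomorphism. Then $\omega_l$ has canonical class $K$, and
\begin{equation*}
\omega_l(\kappa)=\omega(\kappa),\qquad \omega_l(E_i)=\omega(E_i)+l\,\omega(v)+l^2\omega(f)\quad\text{for $i=9,10$}.
\end{equation*}
We have $\omega(f)>0$ by the light cone lemma. Hence for large $l$ the class $[\omega_l]$ is positive on the three classes in Lemma \ref{lem Halphen}.

Let $\omega_0$ be a K\"ahler form on the surface from that lemma, and make the intersections of the three curves orthogonal by a small isotopy. By Theorem \ref{thm MO} there is a symplectic form $\omega'$ cohomologous to $\omega_l$ for which the three surfaces are symplectic. Their orientations are unchanged, since their areas are positive. So they form an admissible triple, and $\omega'$ does not have bounded negativity by Theorem \ref{thm triple}. By Theorem \ref{thm unique}, $\omega'$ is diffeomorphic to $\omega$.
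\end{proof}
Propositions \ref{prop nine} and \ref{prop ten} together prove Theorem \ref{thm rational}.

\section{Bounded negativity problem for elliptic surfaces and hypersurfaces}

We now prove the remaining two parts of Theorem \ref{thm other}.
\begin{thm}\label{thm elliptic}
Every symplectic form on $E(1)$ or $E(2)$ has bounded negativity. For $n\geq 3$ there is a K\"ahler form on $E(n)$ without bounded negativity.
\end{thm}
\begin{proof}
The case $E(1)=X_9$ is contained in Proposition \ref{prop nine}. On the $K3$ surface $E(2)$ the canonical class of a symplectic form is a Seiberg-Witten basic class \cite{T} and hence zero. So every connected symplectic surface has self-intersection at least $-2$.

Let $n\geq 3$. Choose a curve of bidegree $(4,2n)$ in $\CP^1\times\CP^1$ which is general among the curves with a node at a given point. Let $X$ be the minimal resolution of the double covering branched along it. Resolving a node gives the same smooth manifold as smoothing it, so $X$ is diffeomorphic to $E(n)$; see \cite[Section 7.3]{GS}. The two rulings induce an elliptic fibration and a fibration of genus $n-1$ on $X$.

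The fibre of the second fibration over the node has two smooth components. One is the exceptional sphere $C'$. The other is a double covering $C$ of a line, branched in $2n-2$ points, and has genus $n-2\geq 1$. They meet transversely in two points and satisfy $C^2=C'^2=-2$ and $K\cdot(C+C')=2n-4>0$. A general elliptic fibre $S$ is disjoint from $C'$ and meets $C$ transversely in two points. Hence $(C,C',S)$ is admissible for every K\"ahler form on $X$, and Theorem \ref{thm triple} applies.
\end{proof}

Connected symplectic surfaces minimize the genus in their homology class, whatever their self-intersection \cite{OS}. We therefore get a consequence for the minimal genus problem in a range that was left aside in \cite{H1}:
\begin{cor}
For $n\geq 3$ the elliptic surface $E(n)$ contains classes $A$ of arbitrarily negative square whose minimal genus $g$ is given by $2g-2=A^2+|K\cdot A|$.
\end{cor}

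\begin{thm}
A smooth surface of degree $d$ in $\CP^3$ with the Fubini-Study form has bounded negativity if and only if $d\leq 4$.
\end{thm}
\begin{proof}
For $d\leq 4$ the canonical class is a non-positive multiple of the symplectic class, so the adjunction formula gives the bound $-2$.

Let $d\geq 5$. By Moser's theorem all smooth surfaces of degree $d$ are symplectomorphic, so it suffices to find one with an admissible triple. In the plane $\{x_3=0\}$ choose two lines $L$ and $C'$ and a smooth curve $C$ of degree $d-2$ in general position. Let $F(x_0,x_1,x_2)=0$ be the equation of their union. We can assume that $p=[1:0:0:0]$ lies on $C$ and on neither line. Let $S$ be the line $\{x_1=x_2=0\}$, which meets the plane transversely in $p$. For general forms $G_1,G_2$ of degree $d-2$ consider the surface
\begin{equation*}
X=\{F+x_3(x_1G_1+x_2G_2)=0\}.
\end{equation*}
It contains $L$, $C$, $C'$ and $S$, and it is smooth away from these curves by Bertini's theorem. It is smooth at the smooth points of the plane curve $\{F=0\}$, and also at its nodes, where $x_1G_1+x_2G_2\neq 0$. Along $S\setminus\{p\}$ the two normal derivatives $\partial F/\partial x_i+x_3G_i$ have no common zero, because $G_1$ and $G_2$ are general. So $X$ is smooth.

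Intersecting the hyperplane section $L+C+C'$ with $C$ and $C'$ gives $C^2=C'^2=2-d$, while $C\cdot C'=d-2$. The line $S$ is disjoint from $C'$ and meets $C$ transversely in $p$. Finally, $g(C)\geq 1$ and $K\cdot(C+C')=(d-4)(d-1)>0$. Hence $(C,C',S)$ is admissible, and the claim follows from Theorem \ref{thm triple}.
\end{proof}

\end{document}
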